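# Virasoro constraints for X × E, the λ_g conjecture with targets, and the bihamiltonian structure of the DR hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Virasoro conjecture, in all genera, for the product of an arbitrary smooth projective variety with an elliptic curve. We also prove Wang's λ_g conjecture for every target, and the Buryak–Rossi–Shadrin conjecture for every homogeneous cohomological field theory. All three results follow from one identity for double ramification cycles. Semisimplicity is not used.

## 1. Results

### Virasoro constraints

The conjecture of Eguchi–Hori–Xiong and Katz [EHX] is known in genus zero [LT]. In all genera it is known for semisimple targets [Gi, Te] and for curves [OP]. It passes to toric bundles [CGT], and products with a semisimple factor are treated in [N]. Guo–Wu–You [GWY] show that it passes through suitable degenerations if it holds for the components and the gluing divisor. They deduce the case of Enriques surfaces, and report a proof announced by OpenAI for complete intersections.

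Applied to X × E, that degeneration method needs the conjecture for X as an input. We assume nothing about X.

**Theorem A.** *Let X be any smooth complex projective variety and E an elliptic curve. The Virasoro conjecture holds for X × E, in all genera and curve classes and with all insertions, including odd ones.*

We do not prove the Virasoro conjecture for X itself.

### The λ_g conjecture with targets

Wang [Wa] conjectured constraints $\Theta_{g,n,m,\beta}=0$ on the descendant λ_g-integrals of X; we recall them in §5. For a point they are the λ_g theorem [FP]. He proved them for g ≤ 1, and for those X that satisfy the Virasoro conjecture.

**Theorem B.** *Wang's λ_g conjecture holds in all genera for every smooth projective variety.*

### The second Poisson bracket

Buryak–Rossi–Shadrin [BRS, Conjecture 1.13] proposed an explicit bihamiltonian structure for the double ramification (DR) hierarchy of any homogeneous cohomological field theory (CohFT); we recall it in §6. Buryak–Rossi [BR2] proved the semisimple case using [LWZ]. Carlet–Makris–Shadrin [CMS] obtained non-semisimple examples by lifting semisimple theories.

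**Theorem C.** *The Buryak–Rossi–Shadrin conjecture holds for every homogeneous CohFT.*

The relations conjectured by Buryak–Guéré–Rossi [BGR] and proved in [BLS, BSS] make the DR and Dubrovin–Zhang hierarchies Miura equivalent. Hence **the Dubrovin–Zhang hierarchy of every homogeneous CohFT is bihamiltonian, with differential polynomial brackets.**

### Method

We use the key idea of [BGR]: lift a numerical statement about CohFTs to relations among Taylor coefficients, in the ramification variables, of glued DR cycles. Such relations do not depend on semisimplicity.

In [BGR], a factor λ_g kills all gluings along several nodes. We keep those gluings, weight the nodes by the grading operator, and take the first Taylor coefficient. The unwanted terms turn out to be commutators, so they vanish in traces.

## 2. Conventions and cited facts

Let Ω be a CohFT with unit **1** on (V, η), over ℂ or a Novikov ring. It is *homogeneous* if there are a diagonalizable η-skew operator μ, a vector r and a number δ such that, for eigenvectors $v_i$ of μ with eigenvalues $\mu_i$,

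$$\operatorname{Deg}\Omega_{g,n}(v_1,\dots,v_n)+\pi_*\Omega_{g,n+1}(v_1,\dots,v_n,r)=\Big(\sum\mu_i+\tfrac\delta2(2g-2+n)\Big)\Omega_{g,n}(v_1,\dots,v_n).$$

Here Deg is the complex degree. For a variety X take δ = dim X, r = c₁(X), and μ = p − δ/2 on $H^{p,q}(X)$, and let Deg be the first Hodge degree. We only integrate this equation against algebraic classes, where the two meanings of Deg agree.

Formulas are written for even V. They are tensor identities built from even tensors, so they hold for a superspace V with the Koszul sign rule.

Let $e_c$ be an eigenbasis of μ, with eigenvalues $\mu_c$ and dual basis $e^c$. Repeated indices are summed. Define ρ by $\eta(\rho v,w)=\Omega_{0,3}(r,v,w)$. On V[z] put

$$N=z^2\partial_z+z(\mu+1)+\rho,\qquad \Lambda=z\partial_z+\mu+\rho z^{-1},$$

where Λ discards negative powers of z. Then

$$Ny=\Lambda(zy)=z(1+\Lambda)y+\rho y(0).\tag{1}$$

For $x_i\in V[z]$ write $\langle\gamma\,|\,x_1,\dots,x_n\rangle=\int_{\overline{\mathcal M}_{g,n}}\gamma\,\Omega_{g,n}(x_1(\psi_1),\dots,x_n(\psi_n))$.

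We use three known facts about DR cycles.

**(F1)** The class $\mathrm{DR}_g(a)$ is a polynomial in a of degree at most 2g (Pixton–Zagier; see [Sp]). Adding a point of multiplicity 0 pulls it back, and $\mathrm{DR}_g(0)=(-1)^g\lambda_g$ [JPPZ].

**(F2)** For any markings i ≠ j,

$$(a_i\psi_i-a_j\psi_j)\mathrm{DR}_g(a)=\sum(\mathbf 1_{i\in I}-\mathbf 1_{j\in I})\frac{k_1\cdots k_p}{p!}\,\mathrm{DR}_{g_1}(a|_I,-k)\boxtimes\mathrm{DR}_{g_2}(a|_{I^c},k).$$

The sum is over gluings of two stable curves along p ≥ 1 nodes, with all $k_\nu>0$. This follows by subtracting instances of [BSSZ, Theorems 4 and 5].

**(F3)** On curves of compact type put $\theta=\frac12\sum a_i^2\psi_i-\frac12\sum k^2[\text{divisor}]$. The second sum runs over boundary divisors, and k is the total multiplicity on one side. Then $\mathrm{DR}_g(a)=\theta^g/g!$ and $\theta^{g+1}=0$. Moreover, $e^\theta$ is the sum over stable trees with leg factors $e^{a_i^2\psi_i/2}$ and edge factors $(1-e^{k^2(\psi+\psi')/2})/(\psi+\psi')$. See [Ha, JPPZ, CJ].

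Finally put $w_0=r+(1-\delta/2)z\mathbf 1$. Then

$$\langle \mathrm{DR}_g(a,0)\,|\,x_1,\dots,x_n,w_0\rangle=\langle \mathrm{DR}_g(a)\,|\,x_1,\dots,x_n\rangle+\sum_i\langle \mathrm{DR}_g(a)\,|\dots,\Lambda x_i,\dots\rangle.\tag{2}$$

Indeed, if $x_i$ is a monomial of degree $d_i$ in z, only the part of Ω of degree $2g-3+n-\sum d_i$ contributes. Now combine homogeneity, the dilaton equation, and the comparison of ψ-classes under π. The last of these gives the terms $\rho z^{-1}$.

## 3. The main identity

### Operators

We use the Fock space formalism of [EGH, BR1]. Let

$$[a_k^c,a_l^d]=\hbar k\,\delta_{k+l,0}\,\eta^{cd}\qquad(k,l\ne0).$$

These operators act on the Fock space generated by the $a_k$ with k < 0. The operator $a_k$ lowers energy by k. Each energy space is finite-dimensional, and the energy-zero space is a line.

Fix a formal point t ∈ V[z]. An *insertion* x[n] consists of x ∈ V[z] and n ∈ ℤ, and x alone means x[0]. For a nonempty list $S=(x_1[n_1],\dots,x_m[n_m])$ define

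$$H(S)=\sum\frac{\hbar^{g-1}}{l!\,j!}\big\langle \mathrm{DR}_g(-n_1,\dots,-n_m,k_1,\dots,k_l,0^j)\,\big|\,x_1,\dots,x_m,e_{c_1},\dots,e_{c_l},t^{\otimes j}\big\rangle:\!a^{c_1}_{k_1}\cdots a^{c_l}_{k_l}\!:$$

The sum is over stable terms whose multiplicities add up to zero, with all $k_\nu\ne0$. Thus H(S) lowers energy by $\sum n_i$. Its t-derivative in the direction x is H(S, x).

Wick's formula gives the first identity below, and together with (F2) it gives the second:

$$[H(S),a_k^c]=-\hbar k\,H(S,e^c[k]),\tag{3}$$

$$(n_iz_i-n_jz_j)H(S)=\sum_{S=S'\sqcup S'',\ i\in S',\ j\in S''}[H(S'),H(S'')].\tag{4}$$

Here $z_i$ replaces $x_i$ by $zx_i$. In particular the operators C(x) := H(x) commute with each other.

The tensor $m_{cd}=\eta(\mu e_c,e_d)$ is antisymmetric. For V-valued operators write $P\cdot P'=m_{cd}P^cP'^d$. Let M be the operator that kills the vacuum and satisfies $[M,a^c_k]=\mu_ca_k^c$ for each c and k. Then

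$$[M,H(S)]=\sum_{k>0}\big(a_{-k}\cdot H(S,e^\bullet[k])-H(S,e^\bullet[-k])\cdot a_k\big).\tag{5}$$

Put $w=w_0-\Lambda t$ and U = C(w). Equation (2) becomes

$$H(S,w)=H(S)+\sum_iH(\dots,(\Lambda x_i)[n_i],\dots)+[M,H(S)]+\epsilon(S),\tag{6}$$

where ε(S) is the contribution of $\overline{\mathcal M}_{0,3}$ to $H(S,w_0)$. We need two cases:

- $\epsilon(y[-n])=\hbar^{-1}\eta(\rho y(0),e_c)\,a^c_{-n}$ for n ≠ 0;
- ε(S) = 0 if some $x_i$ is divisible by z.

### Two lemmas

A *polynomial family* is a sum $\sum f_c(n,k):\!a^{c_1}_{k_1}\cdots a^{c_l}_{k_l}\!:$ depending on integer parameters n, in which $\sum k_\nu$ equals a fixed linear form in n. Each coefficient of f in ħ must be polynomial in (n, k). By (F1), the H(S) are polynomial families.

**Lemma 1** (cf. [BR1]). *The commutator of two polynomial families is a polynomial family.*

*Proof.* By Wick's formula it suffices to show that, for a polynomial f,

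$$\Big(\sum_{\text{all }k_\nu>0}-\sum_{\text{all }k_\nu<0}\Big)|k_1\cdots k_p|\,f(k),\qquad k_1+\dots+k_p=s,$$

is polynomial in s ∈ ℤ. Take $f=\prod k_\nu^{j_\nu}$. The generating series of the two sums are the expansions at 0 and at ∞ of the rational function $\prod_\nu(\zeta\partial_\zeta)^{j_\nu+1}(1-\zeta)^{-1}$. Its only pole is ζ = 1, so the difference of the two expansions has polynomial coefficients. ∎

Put $W(x,y)=\partial_nH(x[n],y[-n])|_{n=0}$. It is antisymmetric in x and y.

**Lemma 2.** *The total antisymmetrization* $\mathrm{Alt}\,[C(x),W(y,v)]$ *is zero.*

*Proof.* For n + m + l = 0, equation (4) gives

$$[H(x[n],y[m]),H(v[l])]+[H(x[n]),H(y[m],v[l])]=(nz_1-lz_3)H(x[n],y[m],v[l]).$$

Antisymmetrize in x, y, v and take the terms linear in (n, m, l), using Lemma 1. The right side gives zero, because H(zx, y, v) is symmetric in y, v and H(x, y, zv) is symmetric in x, y.

The antisymmetrization of H(x[n], y[m]) is (n − m)/2 times a polynomial family whose value at n = m = 0 is W(x, y). So the left side gives $\frac12(2m-n-l)=\frac32m$ times $\mathrm{Alt}[C(x),W(y,v)]$. ∎

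### The identity

Define V-valued operators

$$J_l(x,n)^c=H(x[n],e^c[l-n]),\qquad J_l(x)=J_l(x,0),\qquad K_l(x)=\partial_nJ_l(x,n)|_{n=0},$$

and put

$$b_l(x,y)=J_{-l}(x)\cdot J_l(y)-J_{-l}(y)\cdot J_l(x).$$

Call an operator-valued bilinear form *exact* if it equals $[C(x),F(y)]-[C(y),F(x)]$ for some linear, energy-preserving F. We also allow ħ-adic limits of such forms on each energy space.

For l ≠ 0 the form $b_l$ is exact. Indeed, $[C(x),J_l(y)]$ is symmetric in x, y, by (3) and the commutativity of the C's. So $F(y)=(\hbar l)^{-1}a_{-l}\cdot J_l(y)$ works. This is the mechanism of Zamolodchikov's factorization argument [Za].

**Proposition 3.** *The following form is exact:*

$$H(Nx,y)-H(x,Ny)-\tfrac\hbar2\,b_0(x,y)-[W(x,y),U].$$

*Proof.* Fix n > 0. Put A = H(x[n]) and B = H(y[−n]), and write $H_n(x,y)=H(x[n],y[-n])$.

**Step 1.** Equation (4) gives $[A,B]=nH_n(zx,y)+nH_n(x,zy)$, and also

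$$nH((zx)[n],y[-n],w)=[H_n(x,y),U]+[A,H(y[-n],w)].$$

By (6) and (1), the left side is

$$n\big(H_n(Nx,y)+H_n(zx,(1+\Lambda)y)+[M,H_n(zx,y)]\big).$$

By (6), (3) and (1), the last commutator on the right is

$$nH_n(zx,(1+\Lambda)y)+nH_n(x,Ny)+[A,[M,B]].$$

Therefore

$$n\big(H_n(Nx,y)-H_n(x,Ny)+[M,H_n(zx,y)]\big)=[H_n(x,y),U]+[A,[M,B]].\tag{7}$$

We restrict to one energy space and take the coefficient of n¹ in (7). The next two steps show that the last term is polynomial in n, and compute this coefficient.

Put $A_l=J_l(x,n)$ and $B_l=J_l(y,-n)$. By (5) and (3), we have $[A,[M,B]]=\Sigma_1+\hbar\Sigma_2$, where

$$\Sigma_1=\sum_{k>0}\big(a_{-k}\cdot[A,B_{k-n}]-[A,B_{-k-n}]\cdot a_k\big),$$

$$\Sigma_2=\sum_{k>0}k\big(A_{n-k}\cdot B_{k-n}+B_{-k-n}\cdot A_{k+n}\big).$$

**Step 2.** In Σ₁ the index k is bounded by the energy. Equation (4) gives

$$[A,J_{k-n}(y)]=nH((zx)[n],y,e^\bullet[k-n])+[C(y),J_k(x,n)].$$

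The difference $B_l-J_l(y)$ is −n times a polynomial family whose value at n = 0 is $K_l(y)$. By Lemma 1, the linear coefficient of $[A,B_{k-n}]$ is therefore

$$H(zx,y,e^\bullet[k])+T_k,\qquad T_k=[C(y),K_k(x)]-[C(x),K_k(y)].$$

By (5), the linear coefficient of Σ₁ is

$$[M,H(zx,y)]+\sum_{k>0}(a_{-k}\cdot T_k-T_{-k}\cdot a_k).\tag{8}$$

**Step 3.** Reindexing gives

$$\Sigma_2=nA_0\cdot B_0+\sum_{l>0}\big((l+n)A_{-l}\cdot B_l+(l-n)B_{-l}\cdot A_l\big)+\sum_{l=1}^n(n-l)P(l,n),$$

where $P(l,n)=A_l\cdot B_{-l}+B_{-l}\cdot A_l$. In the middle sum, l is bounded by the energy. The first two terms have linear coefficient

$$J_0(x)\cdot J_0(y)+\sum_{l>0}b_l+\sum_{l>0}l\big(K_{-l}(x)\cdot J_l(y)+J_{-l}(y)\cdot K_l(x)-(x\leftrightarrow y)\big).\tag{9}$$

Since $m_{cd}$ is antisymmetric, $P(l,n)=m_{cd}[A^c_l,B^d_{-l}]$. This is polynomial in (l, n) by Lemma 1. A polynomial summed over 1 ≤ l ≤ n is a polynomial divisible by n. Hence the last term of Σ₂ has the same linear coefficient as $-\sum_{l=1}^n l\,P(l,0)$.

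Modulo any power of ħ, the degree of P is bounded. By interpolation, that coefficient is then a finite rational combination of values P(l, 0) with l ≥ 1. The antisymmetrization of P(l, 0) in x, y is $(b_{-l}-b_l)/2$, which is exact.

**Step 4.** Put $F(x)=\sum_{k>0}(a_{-k}\cdot K_k(x)-K_{-k}(x)\cdot a_k)$. By (3), the sum in (8) plus ħ times the last sum in (9) equals

$$[C(y),F(x)]-[C(x),F(y)].$$

The term $[M,H(zx,y)]$ occurs on both sides of the linear part of (7) and cancels. Antisymmetrizing what remains in x, y proves the proposition. ∎

On the energy-zero line all commutators vanish, and only $\mathrm{DR}_g(0)=(-1)^g\lambda_g$ contributes. This gives the following.

**Corollary 4.** *For every homogeneous CohFT and every list* $x_S$ *of further insertions,*

$$\langle\lambda_g|x,Ny,x_S\rangle-\langle\lambda_g|Nx,y,x_S\rangle=\sum\langle\lambda_{g_1}|x,x_{S'},\mu e_c\rangle\langle\lambda_{g_2}|e^c,y,x_{S''}\rangle.\tag{10}$$

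*The sum is over stable splittings* $g=g_1+g_2$, $S=S'\sqcup S''$.

## 4. The theory of X × E as a trace

Now let Ω be the Gromov–Witten CohFT of X. Choose $\xi\in H^{0,1}(E)$ and $\xi'\in H^{1,0}(E)$ with ξξ′ = ω, the point class. A general insertion for X × E is

$$t+\alpha\xi+\beta\xi'+s\omega,$$

where t, s, α, β ∈ V[z] and α, β are odd. Let 𝒜(t, s, α, β) be the total ancestor potential of X × E at the origin, with q recording the degree over E. We write $\partial_{s,x}$ for the derivative in s in the direction x, and similarly for the other variables. Odd derivatives act from the left.

Let L be the energy operator, and put

$$Q=C(\alpha),\qquad G=C(s)+H(\beta,\alpha),\qquad Z=\operatorname{Str}(q^Le^G).$$

The odd derivation $d=\partial_{t,\beta}+\partial_{\alpha,s}$ satisfies d² = 0 and dQ = G. Hence dG = 0 and dZ = 0.

### Calculus under the trace

Since the C(x) commute, Q² = 0. Call an operator *Q-closed* if it supercommutes with Q, and *Q-exact* if it is a supercommutator with Q. The supertrace kills the product of a Q-closed and a Q-exact operator.

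Differentiating Q² = 0 and [C(x), Q] = 0 in t shows that C(x), H(x, α) and G are Q-closed. It also gives

$$[C(x),H(y,\alpha)]=[Q,H(x,y)],\qquad[H(x,\alpha),H(y,\alpha)]=-[Q,H(x,y,\alpha)].$$

Therefore:

> **(∗)** In a supertrace of Q-closed operators, the factors C(x), H(x, α) and G supercommute. In particular, applied to Z, the derivative $\partial_{s,x}$ inserts C(x), and $\partial_{\beta,x}$ inserts H(x, α).

This uses only that the C(x) commute and that $\partial_{t,y}C(x)$ is symmetric in x, y.

**Proposition 5.** *We have* 𝒜 = c(q) Z, *where* $c(q)=(\operatorname{Str}q^L)^{-1}$.

For α = β = 0 this is essentially the degeneration formula of [ObP]. To reach the odd classes we trade them for diagonals, as in [ABPZ].

*Proof.* For x ∈ V[z] put

$$\Delta_x=\partial_{s,x}\partial_{t,x}+\partial_{\beta,x}\partial_{\alpha,x}=[d,\partial_{s,x}\partial_{\beta,x}].$$

By the Künneth decomposition, $\Delta_x$ inserts a pair of markings with class $\frac12x\otimes x\otimes[\Delta_E]$. The relative sign is fixed by the vanishing self-intersection of the diagonal: the operator must kill $\frac12\int_E(t+\alpha\xi+\beta\xi'+s\omega)^2=ts+\beta\alpha$.

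Fix $x_1,\dots,x_p\in V[z]$ and formal parameters $u_1,\dots,u_p$.

**Step 1: rubber with diagonals.** Consider maps from possibly disconnected curves to rubber ℙ¹, with at least one interior marking. Two markings i, j define a map to the Losev–Manin space $LM_2=\mathbb P^1$, given by the ratio of their images. The condition that their images coincide is the pullback of the point 1.

Let $R_u$ be the Fock space operator obtained by integrating Ω and ancestor classes over these rubber spaces. We allow any number of markings t, and any number of coincident pairs $\frac12u_j\,x_j\otimes x_j$, with exponential weights. Put $C_u(x)=\partial_{t,x}R_u$.

The points 0, 1, ∞ of LM₂ are linearly equivalent. Over 0 and ∞ the target breaks between the two markings, in the two possible orders, and the virtual class splits [Li]. Hence a coincident pair x ⊗ y contributes $C_u(x)C_u(y)=C_u(y)C_u(x)$. Thus

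$$[C_u(x),C_u(y)]=0,\qquad\partial_{u_j}R_u=\tfrac12C_u(x_j)^2.\tag{11}$$

**Step 2: degeneration.** By the product formula [Be], the invariants of X × E are integrals of Ω over moduli spaces of maps to E. Consider a term with m insertions of sω and no odd insertions. Degenerate E to a cycle of m + 2 projective lines, place the m point conditions on different lines, and apply [Li].

The diagonal conditions extend over the degeneration. Indeed, markings give sections $\sigma_i$ in the smooth locus of the universal expanded target, and we use $c_1(\sigma_i^*\mathcal O(\sigma_j))$. This class vanishes if i and j lie over different lines. Otherwise it is the class pulled back from LM₂ in Step 1.

A line without a point condition contributes the identity. To see this, note that its operator is idempotent, by degeneration. It also equals the identity, coming from trivial cylinders, plus terms of positive weight, where a stable component has weight 2g − 2 + n.

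A line with one point condition contributes $C_u(s)$, by the rigidification lemma of [MP]. At u = 0 the connected components of the source contribute independently, and those without the point condition contribute only as trivial cylinders. So $C_0=C$.

The gluing axioms of Ω turn the degeneration formula into the supertrace of the product of these operators. Closed chains of trivial cylinders are unmarked genus-one components. They are absent from 𝒜, and contribute the factor Str $q^L$. Summing over m gives

$$\big(e^{\sum u_j\Delta_{x_j}}\mathcal A\big)\big|_{\alpha=\beta=0}=c(q)\operatorname{Str}\big(q^Le^{C_u(s)}\big).\tag{12}$$

**Step 3: the same equation for Z.** Build $Q_u,G_u,Z_u$ from $C_u$. By (11), rule (∗) applies to them. Using $G_u=dQ_u$ and then (11), we get

$$\partial_{u_j}Z_u=d\operatorname{Str}\big(q^Le^{G_u}\partial_{u_j}Q_u\big)=d\,\partial_{s,x_j}\partial_{\beta,x_j}Z_u=\Delta_{x_j}Z_u.$$

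Hence (12) also holds with c(q)Z in place of 𝒜.

**Step 4: invariant theory.** Put 𝒫 = 𝒜 − c(q)Z. We have shown that every $\Delta_{x_1}\cdots\Delta_{x_p}\mathcal P$ vanishes at α = β = 0.

The series 𝒜 is invariant under $SL(H^1(E))$, by monodromy and the Zariski density of SL₂(ℤ). So is Z, because H(α, α) = H(β, β) = 0.

Suppose 𝒫 ≠ 0, and consider its component of lowest degree in (α, β). This degree is even, say 2p, and the coefficients are invariant functionals on $H^1(E)^{\otimes2p}$. After polarizing in the $x_j$, we see that they vanish on every product of p copies of the invariant 2-tensor. These products span the invariants, by the first fundamental theorem for SL₂. So the component is zero, a contradiction. ∎

**Proposition 6.** *We have*

$$\Big(\partial_{\beta,N\alpha}-\tfrac\hbar2\,m_{cd}\,\partial_{\beta,e^c}\partial_{\beta,e^d}\Big)\mathcal A=0.\tag{13}$$

*Proof.* Put x = y = α in Proposition 3. Exact forms become limits of Q-exact operators. So

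$$2H(N\alpha,\alpha)-\hbar\,m_{cd}H(e^c,\alpha)H(e^d,\alpha)-[W(\alpha,\alpha),U]$$

has zero supertrace against $q^Le^G$.

By Lemma 2, W(α, α) is Q-closed. Since U = C(w), cyclicity of the supertrace and (∗) show that the commutator contributes zero. Now apply (∗) and Proposition 5. ∎

## 5. Proofs of Theorems A and B

We use Givental's formalism [Gi, CGT]. Give V((z⁻¹)) the symplectic form $\varpi(f,f')=\operatorname{Res}\eta(f(-z),f'(z))\,dz$, and tensor it with H*(E). Let 𝒟 be the total descendant potential of X × E. Put

$$l_0=z\partial_z+\tfrac12+\mu_{X\times E}+z^{-1}c_1\cup,\qquad l_m=z^{-1}(zl_0)^{m+1}.$$

The Virasoro conjecture says that the quantizations $\widehat l_m$ annihilate 𝒟 for m ≥ −1. The usual scalar term for m = 0 is a Chern number, so it vanishes for X × E.

Let 𝔤 be the space of infinitesimal symplectic operators whose normally ordered quantizations annihilate 𝒟. Quantization respects brackets up to a scalar. That scalar is zero if the bracket is odd, or if one of the two operators is a constant endomorphism of H*(X × E). So 𝔤 is closed under brackets of these two kinds.

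### Proof of Theorem A

Let e, f, h act on H¹(E) by

$$e:\xi\mapsto\xi',\qquad f:\xi'\mapsto\xi,\qquad h\xi=\xi,\quad h\xi'=-\xi',$$

and let them kill the remaining basis vectors of H*(E).

**Step 1: the constraint (13).** The operator N is self-adjoint for ϖ, so N ⊗ e is infinitesimally symplectic. Its Hamiltonian is $\pm\frac12\varpi(Nv,v)$, where v is the ξ-component. For

$$v_1=x+\sum p(e_cz^k)\,e^c(-z)^{-k-1},\qquad v_2=y+\sum p'(e_cz^k)\,e^c(-z)^{-k-1},$$

a direct calculation gives

$$\varpi(Nv_1,v_2)=p(Ny)-p'(Nx)+m_{cd}\,p(e^c)\,p'(e^d).$$

The ξ-component has position α and momentum ħ∂_β. Hence the operator in (13) is, up to sign, the quantization of N ⊗ e.

**Step 2: descendants.** Let N₀ be N with ρ replaced by c₁(X)∪. Up to a scalar, $\mathcal D=\widehat S^{-1}\mathcal A$, where S is the genus-zero fundamental solution [Gi]. We have $S=S_X\otimes1$, since maps from rational curves to E are constant.

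The divisor equation and homogeneity give $NS_X=S_XN_0$. So the quantization of N₀ ⊗ e acts on 𝒟 by a scalar. This operator has nonzero SL₂-weight and 𝒟 is invariant, so the scalar is zero. Thus N₀ ⊗ e ∈ 𝔤.

**Step 3: three more elements of 𝔤.**

- 1 ⊗ f ∈ 𝔤, by SL₂-invariance.
- 1 ⊗ ι ∈ 𝔤, where ι = ∂/∂ξ sends ξ ↦ 1 and ω ↦ ξ′. Indeed, d𝒜 = 0 is the corresponding statement for ∂/∂ξ′, which commutes with S. Now apply SL₂.
- z⁻¹ ⊗ (ξ∪) ∈ 𝔤. This is the string equation with ξ in place of 1. It holds because the pushforward of ev*ξ along the universal curve vanishes for degree reasons.

**Step 4: brackets.** The bracket of N₀ ⊗ e with 1 ⊗ f gives N₀ ⊗ h ∈ 𝔤.

Write ξ∪ = a + b, where a sends 1 ↦ ξ and b sends ξ′ ↦ ω. Then ha = a, bh = −b and ah = hb = 0. Bracketing z⁻¹ ⊗ (a + b) with N₀ ⊗ h a total of m + 1 times gives

$$N_0^{m+1}z^{-1}\otimes a+z^{-1}N_0^{m+1}\otimes b\in\mathfrak g.$$

These are analogues of the odd Virasoro operators of [OP].

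The supercommutators [ι, a] and [ι, b] are the projectors Π₋ onto ⟨1, ξ⟩ and Π₊ onto ⟨ξ′, ω⟩. Hence

$$N_0^{m+1}z^{-1}\otimes\Pi_-+z^{-1}N_0^{m+1}\otimes\Pi_+\in\mathfrak g.\tag{14}$$

The Hodge grading of E equals ±½ on the image of Π±. So $zl_0$ equals N₀ on the image of Π₊, and $N_0-z=zN_0z^{-1}$ on the image of Π₋. Thus (14) is exactly $l_m$. ∎

### Proof of Theorem B

Let $F^\lambda=\sum(-\hbar)^gF_g^\lambda$, where $F^\lambda_g$ is the genus-g descendant potential of X with λ_g inserted. Put

$$\mathbf f(t)=t-z\mathbf 1+\sum\big(\partial_{t,e_cz^k}F^\lambda\big)\,e^c(-z)^{-k-1}.$$

Wang's expression $\Theta_{g,n,m,c}$ is, up to sign, the coefficient of $\hbar^g$ in

$$\varpi\big(N_0^{n+1}z^{-1}\mathbf f,\ \partial_{t,e_cz^m}\mathbf f\big).\tag{15}$$

Expanding the pairing gives the four lines of his definition in [Wa, §1.2]. His conjecture is that (15) vanishes for all n ≥ −1.

In degree zero over E, the virtual class of X × E is $(-1)^g\lambda_g[\overline{\mathcal M}(X)]^{\rm vir}\times[E]$. Therefore

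$$\hbar\log\mathcal D|_{q=0}=\partial_{t,s}F^\lambda+\partial_{t,\beta}\partial_{t,\alpha}F^\lambda.$$

In $\hbar\,\mathcal D^{-1}\widehat l_n\mathcal D=0$, set q = α = β = 0 and take the part linear in s. The second derivatives of log 𝒟 that occur are independent of s, so they drop out. By (14), what remains is (15). ∎

## 6. Proof of Theorem C

### The statement

Encode the differential monomial $u^{c_1}_{j_1}\cdots u^{c_n}_{j_n}$ by the symbol $a_1^{j_1}\cdots a_n^{j_n}$. With weights $\varepsilon^{2g}/n!$, the local functionals $\bar g$ and $\bar g_{c,d}$ (d ≥ 0) of [BRS] have symbols

$$\langle\lambda_g\mathrm{DR}_g(a)\,|\,e_{c_1},\dots,e_{c_n}\rangle,\qquad\langle\lambda_g\mathrm{DR}_g(0,a)\,|\,e_cz^d,e_{c_1},\dots,e_{c_n}\rangle.$$

Also $\bar g_{c,-1}=\int\eta_{cb}u^b\,dx$. Put $P_{c,d}=\delta\bar g_{c,d}/\delta u$.

Let $\mathsf L=\sum L_j\partial_x^j$ be the linearization of $\delta\bar g/\delta u$, with both indices raised, and put $\mathsf L'=\sum jL_j\partial_x^{j-1}$. In the form of [BRS, Lemma 1.14], the two skew-adjoint operators are

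$$\mathsf K_1=\eta^{-1}\partial_x,\qquad \mathsf K_2=\partial_x\mathsf L(\tfrac12-\mu)+(\tfrac12-\mu)\mathsf L\partial_x+\rho\eta^{-1}\partial_x+\partial_x\mathsf L'\partial_x.$$

The conjecture says that they are compatible Poisson operators, and that

$$\mathsf K_2P_{c,d}=(d+\tfrac32+\mu_c)\,\mathsf K_1P_{c,d+1}+\rho_c^b\,\mathsf K_1P_{b,d}\qquad(d\ge-1).\tag{16}$$

### Notation

We work on compact type and multiply by λ_g before integrating. Markings 1 and 2 carry insertions x and y.

For families of classes Γ and Γ′, let Γ ⊠ Γ′ be the sum over boundary divisors separating 1 from 2, with Γ on the side of 1. Call the branches of the node h (on the side of 1) and h′. Let $k=-a_h=a_{h'}$, and let Γ ∗ Γ′ be the same sum weighted by k. The product ∗ is associative.

Define

$$\mathfrak d(\Gamma)=\langle\lambda_g\Gamma\,|\,x,Ny,\dots\rangle-\langle\lambda_g\Gamma\,|\,Nx,y,\dots\rangle-\langle\lambda_g\,\mu_h(\Gamma\boxtimes\Gamma)\,|\,x,y,\dots\rangle,$$

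where $\mu_h$ applies μ to the insertion at h. In formulas for 𝔡, a class stands for its integral $\langle\lambda_g\cdot|\,x,y,\dots\rangle$.

### Step 1: from λ_g to $\lambda_ge^\theta$

Expand $\Phi=e^\theta$ in trees by (F3). At each vertex on the path from 1 to 2, apply (10) to the two half-edges on the path. Add all these equations.

At a leg we have $Ne^{a^2z/2}=e^{a^2z/2}(N+a^2z^2/2)$. At an edge of the path, put σ = ψ_h + ψ_{h′}. Since ρ is self-adjoint and μ is skew,

$$(N_h-N_{h'})\frac{1-e^{k^2\sigma/2}}{\sigma}\,\eta^{-1}=\Big(\mu_h-e^{k^2\sigma/2}\big(\mu_h+\tfrac{k^2}2(\psi_h-\psi_{h'})\big)\Big)\eta^{-1}.$$

The first term $\mu_h$ cancels against the right sides of (10). The exponential supplies the leg factors of Φ on the two sides of the edge.

Let R and R′ denote multiplication by $a_1\psi_1$ and $-a_2\psi_2$, applied to the first and second distinguished marking of a family. We obtain

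$$2\mathfrak d(\Phi)=(R^2-R'^2)\Phi+(R'\Phi)*\Phi-\Phi*(R\Phi).\tag{17}$$

### Step 2: from $e^\theta$ to DR

Let a dot denote $\partial_{a_1}-\partial_{a_2}$. Differentiating θ gives

$$\dot\Phi=(R+R')\Phi-\Phi*\Phi.\tag{18}$$

Subtract (R − R′) times (18) from (17). Then use (18) again, together with associativity:

$$2\mathfrak d(\Phi)-(R-R')\dot\Phi=((R+R')\Phi)*\Phi-\Phi*((R+R')\Phi)=\dot\Phi*\Phi-\Phi*\dot\Phi.$$

By (F3), the part of Φ of top degree 2g in a is D = DR_g(a). Taking top-degree parts here and in (18) gives

$$2\mathfrak d(D)=(R-R')\dot D+\dot D*D-D*\dot D,\qquad(R+R')D=D*D.\tag{19}$$

The derivative of the second equation is

$$(\psi_1+\psi_2)D+(R+R')\dot D=D\boxtimes D+\dot D*D+D*\dot D.$$

Now set a₂ = 0, so that R′ = 0 at the marking 2, and eliminate $R\dot D-D*\dot D$. The result is

$$\mathfrak d(D)=\dot D*D+\tfrac12D\boxtimes D-\tfrac12(\psi_1+\psi_2)D.$$

For $x=e_\nu$ and $y=e_cz^d$, this reads

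$$\big((d+\tfrac32+\mu_c)\psi_2+\rho_2\big)D=\big((\tfrac12+\mu_\nu)\psi_1+\rho_1\big)D+(\tfrac12+\mu_h)D\boxtimes D+\dot D*D,\tag{20}$$

where $\rho_i$ applies ρ at the marking i.

### Step 3: the recursion

For d ≥ 0, the ν-component of $P_{c,d}$ has symbol D, with the insertions just chosen. The operator ∂ₓ multiplies this symbol by −a₁.

Lower the free index of $\mathsf K_2P_{c,d}$; this changes the sign of μ. Its four terms then have symbols

$$-a_1(\tfrac12+\mu_h)D\boxtimes D,\qquad-(\tfrac12+\mu_\nu)D*D,\qquad-a_1\rho_1D,\qquad-a_1\dot D*D.$$

For the last term, note that $\mathsf L'\partial_x$ acts on the first factor by $a_h\partial_{a_h}$, with a₁ eliminated, and that $a_h=-k$.

By (19), $D*D=a_1\psi_1D$. So (20) multiplied by −a₁ is (16).

For d = −1, the vector $P_{c,-1}$ is constant. Then (16) follows from $\partial\bar g/\partial u^c=\bar g_{c,0}$, as already observed in [BRS].

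### Step 4: the Jacobi identity

We first show that a differential operator killing all the $P_{c,d}$ is zero. By taking its lowest term in ε, we may set ε = 0.

Consider the square matrix $\big(\partial_x^j(P_{c,d})_\nu\big)$ with 0 ≤ j ≤ m and 0 ≤ d + 1 ≤ m. Along u = x**1**, the string equation gives $(P_{c,d})_\nu=\eta_{c\nu}x^{d+1}/(d+1)!$. So at the jet of this curve at x = 0, the matrix equals $\eta_{c\nu}\delta_{j,d+1}$. Its determinant is therefore nonzero. Differential polynomials form an integral domain, so the claim follows.

Now let 𝖪 = 𝖪₂ − κ𝖪₁ with κ ∈ ℂ. The Jacobi identity says that the commutator of two Hamiltonian vector fields is, up to the conventional sign, the Hamiltonian vector field of the bracket. The defect is a bidifferential operator in the two variational derivatives [Ol, §7.1].

By (16), the 𝖪-Hamiltonian vector field of each $\bar g_{c,d}$ is a constant linear combination of DR flows. These flows commute and preserve all the $\bar g_{b,d'}$ [Bu]. So the defect vanishes on all pairs $(P_{c,d},P_{b,d'})$. Applying the claim in each argument shows that it is zero. Thus 𝖪 is Poisson for every κ. ∎

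## References

- [ABPZ] H. Argüz, P. Bousseau, R. Pandharipande, D. Zvonkine, *Gromov–Witten theory of complete intersections via nodal invariants*, J. Topol. 16 (2023).
- [Be] K. Behrend, *The product formula for Gromov–Witten invariants*, J. Algebraic Geom. 8 (1999).
- [BGR] A. Buryak, J. Guéré, P. Rossi, *DR/DZ equivalence conjecture and tautological relations*, arXiv:1705.03287.
- [BLS] X. Blot, D. Lewański, S. Shadrin, *On the strong DR/DZ equivalence conjecture*, arXiv:2405.12334.
- [BR1] A. Buryak, P. Rossi, *Double ramification cycles and quantum integrable systems*, Lett. Math. Phys. 106 (2016).
- [BR2] A. Buryak, P. Rossi, *Bihamiltonian structure of the DR hierarchy in the semisimple case*, arXiv:2408.12397.
- [BRS] A. Buryak, P. Rossi, S. Shadrin, *Towards a bihamiltonian structure for the double ramification hierarchy*, arXiv:2007.00846.
- [BSS] X. Blot, A. Sauvaget, S. Shadrin, *The master relation for polynomiality and equivalences of integrable systems*, arXiv:2406.16632.
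- [BSSZ] A. Buryak, S. Shadrin, L. Spitz, D. Zvonkine, *Integrals of ψ-classes over double ramification cycles*, Amer. J. Math. 137 (2015).
- [Bu] A. Buryak, *Double ramification cycles and integrable hierarchies*, Comm. Math. Phys. 336 (2015).
- [CGT] T. Coates, A. Givental, H.-H. Tseng, *Virasoro constraints for toric bundles*, Forum Math. Pi 12 (2024).
- [CJ] E. Clader, F. Janda, *Pixton's double ramification cycle relations*, Geom. Topol. 22 (2018).
- [CMS] G. Carlet, D. Makris, S. Shadrin, *Lifts of partial cohomological field theories and examples of bi-Hamiltonian structures in the non-semisimple case*, arXiv:2607.22084.
- [EGH] Y. Eliashberg, A. Givental, H. Hofer, *Introduction to symplectic field theory*, Geom. Funct. Anal., special volume (2000).
- [EHX] T. Eguchi, K. Hori, C.-S. Xiong, *Quantum cohomology and Virasoro algebra*, Phys. Lett. B 402 (1997).
- [FP] C. Faber, R. Pandharipande, *Hodge integrals, partition matrices, and the λ_g conjecture*, Ann. of Math. 157 (2003).
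- [Gi] A. Givental, *Gromov–Witten invariants and quantization of quadratic Hamiltonians*, Mosc. Math. J. 1 (2001).
- [GWY] S. Guo, L. Wu, L. You, *Virasoro operators for relative Gromov–Witten theory*, arXiv:2611.30566.
- [Ha] R. Hain, *Normal functions and the geometry of moduli spaces of curves*, Handbook of Moduli I (2013).
- [JPPZ] F. Janda, R. Pandharipande, A. Pixton, D. Zvonkine, *Double ramification cycles on the moduli spaces of curves*, Publ. Math. IHÉS 125 (2017).
- [Li] J. Li, *A degeneration formula of GW-invariants*, J. Differential Geom. 60 (2002).
- [LT] X. Liu, G. Tian, *Virasoro constraints for quantum cohomology*, J. Differential Geom. 50 (1998).
- [LWZ] S.-Q. Liu, Z. Wang, Y. Zhang, *Linearization of Virasoro symmetries associated with semisimple Frobenius manifolds*, arXiv:2109.01846.
- [MP] D. Maulik, R. Pandharipande, *A topological view of Gromov–Witten theory*, Topology 45 (2006).
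- [N] *A note on Virasoro constraints for products*, arXiv:2603.22486.
- [ObP] G. Oberdieck, A. Pixton, *Holomorphic anomaly equations and the Igusa cusp form conjecture*, arXiv:1706.10100.
- [Ol] P. Olver, *Applications of Lie Groups to Differential Equations*, 2nd ed., Springer (1993).
- [OP] A. Okounkov, R. Pandharipande, *Virasoro constraints for target curves*, Invent. Math. 163 (2006).
- [Sp] P. Spelier, *Polynomiality of the double ramification cycle*, arXiv:2401.17421.
- [Te] C. Teleman, *The structure of 2D semi-simple field theories*, Invent. Math. 188 (2012).
- [Wa] X. Wang, *Hodge integrals and λ_g conjecture with target varieties*, arXiv:2412.05287.
- [Za] A. Zamolodchikov, *Expectation value of composite field T T̄ in two-dimensional quantum field theory*, arXiv:hep-th/0401146.
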